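\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}
\def\T{\mathbb{T}^2}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\begin{document}
\begin{center}
{\Large \bf Destruction of all invariant graphs on the two-torus\\ by $C^2$-small perturbations of the metric}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study when all the invariant graphs of a geodesic flow or a mechanical system on the two-torus can be destroyed at once. The first result shows that, for any $r<5/2$, a $C^r$-small change of the potential removes every continuous invariant graph from every supercritical energy level. The unperturbed system is arbitrary. The second result shows that the Riemannian metrics without continuous invariant graphs form a $C^2$-open set which is $C^r$-dense in every conformal class. In particular they are open and dense in the $C^2$ topology; density was previously known in the $C^{1,\beta}$ topology for $\beta<1/3$. We also prove that a $C^r$-generic potential, $2\le r<5/2$, has no invariant graph at any supercritical energy.
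\end{abstract}

\section{Introduction}

Hedlund \cite{Hed} proved in the 1930s that every Riemannian two-torus carries minimal geodesics of every asymptotic direction. Sometimes the minimal geodesics of one direction foliate the torus, and then their velocities form an invariant graph of the geodesic flow. These graphs are the barriers that prevent a geodesic from changing its direction. By the KAM theorem they exist for all metrics that are $C^k$-close to a flat one, when $k$ is large. So it is natural to ask in which topologies all of them can be removed by a small perturbation.

The basic example is Bangert's big bump \cite{Ba}, a region that no minimal geodesic crosses. Using small bumps, Ruggiero \cite{R1} showed that the metrics without continuous invariant graphs are open and dense in the $C^1$ topology, and he obtained a $C^1$ density theorem for mechanical systems \cite{R2}. Pacheco and Ruggiero \cite{PR} improved the density of such metrics to the $C^{1,\beta}$ topology, $\beta<1/3$. None of these topologies controls the curvature. To our knowledge the problem has remained open in the $C^2$ topology, in which the geodesic flow and its derivative vary continuously.

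The known results in finer topologies restrict either the system or the graph. Herman \cite{Her} and Wang \cite{W} destroy all invariant graphs, but they start from an integrable system. Mather \cite{M} and Cheng and Wang \cite{CW} destroy the graph with one prescribed rotation vector. The recent $C^2$ form of Ma\~n\'e's conjecture for twist maps \cite{A} also concerns a prescribed cohomology class. In the present paper we start from an arbitrary metric and treat all directions together, in the $C^2$ topology and somewhat beyond it.

Let $g$ be a $C^\infty$ Riemannian metric on $\T=\R^2/\Z^2$, with norm $|\cdot|$, and let $W$ be a $C^2$ function on $\T$. Newton's equation
\begin{equation}\label{newton}
\nabla_{\dot x}\dot x=-\grad W(x)
\end{equation}
preserves the energy $\frac12|\dot x|^2+W(x)$. We only consider supercritical energies, that is, $E>\max W$. An {\bf invariant graph} of $(g,W,E)$ is a continuous vector field $\xi$ on $\T$ such that $\frac12|\xi|^2+W\equiv E$ and $\{(x,\xi(x))\}$ is invariant under the flow of \eqref{newton}. The geodesic flow of $g$ is the case $W=0$, $E=\frac12$. By the Maupertuis principle, $(g,W,E)$ has an invariant graph if and only if the geodesic flow of $(E-W)g$ has one.

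For non-integer $r$, the $C^r$ norm is the H\"older norm. We denote by $c^r(\T)$ the closure of $C^\infty(\T)$ in the $C^r$ norm, so that $c^2(\T)=C^2(\T)$.

\begin{Thm}\label{main}
Let $g$ be a $C^\infty$ metric on $\T$, let $U\in C^\infty(\T)$, and let $2\le r<5/2$. For every $\varepsilon>0$ there is $V\in c^r(\T)$ with $\|V\|_{C^r}<\varepsilon$ such that $(g,U+V,E)$ has no invariant graph for any $E>\max(U+V)$.
\end{Thm}

On a single energy level the perturbation can be taken smooth. This settles the problem for Riemannian metrics.

\begin{Thm}\label{metrics}
Among the $C^\infty$ metrics on $\T$, those whose geodesic flow has no invariant graph form a $C^2$-open set. For every $r<5/2$, this set is $C^r$-dense in each conformal class.
\end{Thm}

\begin{Cor}\label{gaps}
There is a $C^2$-open and dense set of $C^\infty$ metrics on $\T$ such that, for every irrational direction, the minimal geodesics with that asymptotic direction miss a nonempty open subset of $\T$.
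\end{Cor}

For mechanical systems we obtain a generic statement that covers all energies.

\begin{Thm}\label{generic}
Let $g$ be a $C^\infty$ metric on $\T$ and let $2\le r<5/2$. There is a residual subset $\mathcal R\subset c^r(\T)$ such that, for all $W\in\mathcal R$ and all $E>\max W$, the system $(g,W,E)$ has no invariant graph.
\end{Thm}

The proof compares two estimates. An invariant graph, however irregular its dynamics, produces at arbitrarily small scales $s$ any given number of curves which pass at distance about $s$ from each other and whose actions agree up to nearly $s^3$. A random potential of regularity $\rho$ changes these actions independently, by amounts of order $s^{\rho+1/2}$. If $\rho<5/2$, such coincidences are so unlikely that they can be excluded for all directions and energies together.

The second estimate adapts the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}. A qualitative predecessor is the theorem of Bernard and Contreras \cite{BC}, which bounds the number of ergodic minimizing measures of a generic potential in all cohomology classes at once. Comparing actions along the convergents of the rotation number goes back to Mather \cite{M}. Independent random perturbations at many scales were recently used by Tang and Li \cite{TL} for volume-preserving diffeomorphisms.

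\section{Proof of Theorem \ref{main}}

We begin with some classical facts about invariant graphs, whose short proofs we include.

\begin{Lem}\label{lip}
Let $\xi$ be an invariant graph of $(g,W,E)$.
\begin{itemize}
\item[(a)] $\xi$ is Lipschitz. Its Lipschitz constant depends only on upper bounds for the $C^2$ norms of $g$, $g^{-1}$, $W$, and for $E-W$ and $(E-W)^{-1}$.
\item[(b)] The $1$-form $\theta=g(\xi,\cdot)$ is closed.
\item[(c)] There is a smooth simple closed curve $\Sigma$, transverse to $\xi$, which every orbit of $\xi$ meets in bounded time.
\end{itemize}
\end{Lem}

\begin{proof}
(a) The orbits of $\xi$ are geodesics of the $C^2$ metric $(E-W)g$, and they never cross transversally. Take two points at small distance $d$, and let $\vartheta$ be the angle between the lines spanned by $\xi$ at these points. Choose affine coordinates whose first axis bisects this angle. Over an interval of uniform size, the two orbits are graphs of solutions of one equation $y''=F(t,y,y')$ with $F$ uniformly Lipschitz. Their difference $D$ satisfies
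$$|D''|\le C(|D|+|D'|),\qquad |D(0)|\le Cd,\qquad |D'(0)|\ge c\vartheta-Cd.$$
If $\vartheta/d$ were larger than a uniform constant, $D$ would have a simple zero, which is impossible. So the line field $\R\xi$ is uniformly Lipschitz. Since $\xi$ is continuous and $|\xi|=\sqrt{2(E-W)}$, so is $\xi$.

(b) At each point where $\xi$ is differentiable we have
$$d\theta(\xi,v)=g(\nabla_\xi\xi,v)-g(\nabla_v\xi,\xi)=-dW(v)+dW(v)=0.$$
As $\xi\ne0$ and the dimension is two, $d\theta=0$ almost everywhere. The form $\theta$ is Lipschitz, so it is closed.

(c) We follow Tischler \cite{Ti}. Since $\theta(\xi)>0$, we can approximate $\theta$ uniformly by a smooth closed form with rational periods which is still positive on $\xi$. A positive multiple of this form has a primitive integral class. Hence it is the differential of a submersion $\T\to\R/\Z$ with connected fibres. Let $\Sigma$ be one of the fibres.
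\end{proof}

Fix an invariant graph $\xi$ and a curve $\Sigma$ as above. The letters $C$ and $c$ will denote positive constants that do not depend on the scale under consideration. We identify $\Sigma$ smoothly with $\R/\Z$ and write $|I|$ for the length of an arc $I\subset\Sigma$. Let $\phi_t$ be the flow of $\xi$. Its first return map $f:\Sigma\to\Sigma$ is an orientation-preserving homeomorphism. Fix $t_1>0$ smaller than every return time. Then $(y,t)\mapsto\phi_t(y)$ is a bi-Lipschitz embedding of $\Sigma\times[0,t_1]$.

The {\em passage} of $y\in\Sigma$ is the orbit segment from $y$ to $f(y)$, without its final point. For $I\subset\Sigma$, let $B(I)$ be the union of the passages of the points of $I$. Disjoint sets $I$ give disjoint sets $B(I)$.

The {\em action} and the {\em excess} of a Lipschitz curve $\sigma$ are
\begin{equation}\label{action}
\ell(\sigma)=\int\sqrt{2(E-W(\sigma))}\,|\dot\sigma|\,dt,\qquad
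e(\sigma)=\ell(\sigma)-\int_\sigma\theta .
\end{equation}
The integrand of $e(\sigma)$ is $|\xi||\dot\sigma|-g(\xi,\dot\sigma)$, so that
\begin{equation}\label{excess}
0\le e(\sigma)\le\frac12\int|\dot\sigma-\xi(\sigma)|^2\,dt .
\end{equation}

\begin{Lem}\label{slide}
Let $I\subset\Sigma$ be a closed arc with endpoints $y,y'$, in either order. There is a Lipschitz curve from $y$ to $f(y')$, of length at most $C$ and excess at most $C|I|^2$, which lies in $B(I)$ except for its final point.
\end{Lem}

\begin{proof}
Let $y(t)$, $0\le t\le t_1$, run through $I$ from $y$ to $y'$ at constant speed. Put $\sigma(t)=\phi_t(y(t))$, and after time $t_1$ follow the orbit of $y'$ up to $f(y')$. The flow is Lipschitz for bounded times, so $|\dot\sigma-\xi(\sigma)|\le C|I|$ almost everywhere. Now apply \eqref{excess}.
\end{proof}

We call this curve the {\em slide across $I$}. If $I$ is a point, it is just a passage.

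\begin{Def}\label{fan}
Let $k\ge1$. Divide a closed arc $J\subset\Sigma$ into $k+1$ arcs $J_0,\dots,J_k$ of equal length, with midpoints $x_0,\dots,x_k$. A {\em $k$-fan over $J$} is a family of Lipschitz curves $\sigma_0,\dots,\sigma_k$ in $\T$ such that:
\begin{itemize}
\item[(F1)] $\sigma_i$ runs through the passage of $x_i$ and meets $B(J)$ nowhere else;
\item[(F2)] either all the $\sigma_i$ are closed and freely homotopic, or they all have the same endpoints and are homotopic relative to them;
\item[(F3)] each $\sigma_i$ has length at most $|J|^{-2}$.
\end{itemize}
The {\em excess of the fan} is $\max_i e(\sigma_i)$.
\end{Def}

The theorem follows from two propositions. The first one is deterministic and holds for every invariant graph.

\begin{Prop}\label{exist}
Let $k\ge1$ and $2<\beta<3$. There are arbitrarily short arcs $J\subset\Sigma$ which carry a $k$-fan of excess at most $|J|^\beta$.
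\end{Prop}

\begin{proof}
Suppose, on the contrary, that
\begin{equation}\label{contra}
\text{every $k$-fan over a sufficiently short arc $J$ has excess larger than $|J|^\beta$.}
\end{equation}

{\bf Step 1.} {\em Every sufficiently short closed arc $J$ meets $f^t(J)$ for some $t$ with $1\le t\le 2|J|^{-3/2}$.}

Suppose that $J$ does not, and put $m=\lceil|J|^{-3/2}\rceil$. Then $f^t(J)\cap J=\emptyset$ for $0<|t|\le m+1$. The arcs $f(J),\dots,f^m(J)$ are pairwise disjoint, and so are $f^{-1}(J),\dots,f^{-m}(J)$. Hence there are $t_-\in[-m,-1]$ and $t_+\in[1,m]$ with $|f^{t_\pm}(J)|\le1/m$.

Let $[x_0,x_i]$ denote the subarc of $J$ between $x_0$ and $x_i$. The curve $\sigma_i$ starts at $f^{t_-}(x_0)$, slides across $f^{t_-}([x_0,x_i])$, follows the orbit of $x_i$ up to $f^{t_+}(x_i)$, and slides back across $f^{t_+}([x_0,x_i])$. It ends at $f^{t_++1}(x_0)$. These curves have length at most $Cm$ and form a $k$-fan over $J$. Their excess is at most $C/m^2\le C|J|^3$. For short $J$ this contradicts \eqref{contra}.

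\smallskip
Step 1 shows that $f$ has no wandering arc. By Poincar\'e's classification \cite[Chapter 11]{KH}, either all points are periodic with the same period, or $f$ is conjugate to an irrational rotation. In the first case the closed orbits through $x_0,\dots,x_k$ form a fan of excess zero over any short arc, which contradicts \eqref{contra}. So we may assume the second case.

Let $\alpha$ be the rotation number of $f$ and $\mu$ its invariant probability measure. Define
$$\Lambda(\epsilon)=\max\{|I|: I\subset\Sigma\text{ is an arc with }\mu(I)=\epsilon\}.$$
The function $\Lambda$ is increasing and tends to $0$ with $\epsilon$. Averaging over all arcs of measure $\epsilon$ gives $\Lambda(\epsilon)\ge\epsilon$. Subdividing an arc gives $\Lambda(N\epsilon)\le N\Lambda(\epsilon)$ for integers $N\ge1$, and therefore
\begin{equation}\label{dens}
\frac{\Lambda(\epsilon')}{\epsilon'}\ge\frac12\,\frac{\Lambda(\epsilon)}{\epsilon}\qquad\text{if }\epsilon'\le\epsilon .
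\end{equation}
Write $\|\cdot\|_\Z$ for the distance to $\Z$. Let $q_n$ be the denominators of the convergents of $\alpha$, and put $\epsilon_n=\|q_n\alpha\|_\Z$. Recall that $\epsilon_n$ decreases strictly to $0$, that $\epsilon_{n-1}>1/(2q_n)$, and that $\|t\alpha\|_\Z\ge\epsilon_{n-1}$ for $0<|t|<q_n$.

\smallskip
{\bf Step 2.} {\em For all large $n$,}
\begin{equation}\label{two}
\Lambda(\epsilon_n)^2\ge c\,\Lambda(\epsilon_{n-1})^\beta
\qquad\text{\em and}\qquad
\epsilon_{n-1}\,\Lambda(\epsilon_{n-1}^2)\ge c\,\Lambda(\epsilon_{n-1})^\beta .
\end{equation}

Write $q=q_n$ and $\epsilon=\epsilon_{n-1}$. Choose a closed arc $J$ with $\mu(J)=\epsilon/2$ and
$$|J|=\Lambda(\epsilon/2)\ge\Lambda(\epsilon)/2.$$
It is disjoint from $f^t(J)$ for $0<t<q$, so Step 1 gives $q\le2|J|^{-3/2}$.

Let $x$ be one of the points $x_i\in J$, and let $I$ be the closed arc of measure $\epsilon_n$ between $x$ and $f^{-q}(x)$. Since $\epsilon_n<\epsilon$, the arcs $f^t(I)$, $0\le t<q$, are pairwise disjoint. For $0<t<q$, the endpoints $f^t(x)$ and $f^{t-q}(x)$ of $f^t(I)$ are both at $\mu$-distance at least $\epsilon$ from $x$. As $\mu(f^t(I))<\epsilon$, the whole arc is at $\mu$-distance at least $\epsilon$ from $x$. Hence
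\begin{equation}\label{avoid}
f^t(I)\cap J=\emptyset\qquad(0<t<q).
\end{equation}

Take any monotone sequence $x=y_0=y_1,\,y_2,\dots,y_q=f^{-q}(x)$ in $I$. For $t=0,\dots,q-1$, slide across $f^t([y_t,y_{t+1}])$, from $f^t(y_t)$ to $f^{t+1}(y_{t+1})$. Together these slides form a closed curve $\sigma$ of length at most $Cq$, with
$$e(\sigma)\le C\sum_{t=1}^{q-1}\big|f^t([y_t,y_{t+1}])\big|^2 .$$
By \eqref{avoid}, $\sigma$ satisfies (F1). It is homotopic to the orbit segment from $x$ to $f^q(x)$ followed by the arc $f^q(I)$, and this loop depends continuously on $x\in J$. So the curves obtained for $x=x_0,\dots,x_k$ form a $k$-fan, whatever sequences $(y_t)$ we use. We make two choices.

First, cross the whole of $I$ in a single slide. Then $e(\sigma)\le C\Lambda(\epsilon_n)^2$, and \eqref{contra} gives the first inequality.

Second, put $m=\lfloor q/2\rfloor$ and divide $I$ into consecutive arcs $I_1,\dots,I_m$ of equal measure, starting from $x$. This measure is $\epsilon_n/m\le3\epsilon/q\le6\epsilon^2$. For $\tau\in\{0,\dots,q-1-m\}$, consider the sequence which crosses $I_l$ at time $t=\tau+l$ and is constant at the other times. We have
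$$\sum_{\tau}\sum_{l=1}^m|f^{\tau+l}(I_l)|\le\sum_{t=1}^{q-1}|f^t(I)|\le1 .$$
So for some $\tau$ the inner sum is at most $2/q\le4\epsilon$. Each of its terms is at most $6\Lambda(\epsilon^2)$. For this $\tau$ we get $e(\sigma)\le C\epsilon\Lambda(\epsilon^2)$, and \eqref{contra} gives the second inequality.

\smallskip
{\bf Step 3.} {\em The inequalities \eqref{two} cannot hold for all large $n$.}

Put
$$u_n=-\log\Lambda(\epsilon_n),\qquad v_n=-\log\epsilon_n,\qquad z_n=-\log\Lambda(\epsilon_n^2),\qquad a_n=v_n/u_n .$$
Then $u_n\to\infty$, $a_n\ge1$ and $z_n\ge u_n$. The inequalities \eqref{two} say that
\begin{equation}\label{logs}
u_n\le\tfrac\beta2\,u_{n-1}+C,\qquad z_n\le\beta u_n-v_n+C .
\end{equation}
The second one shows that $a_n$ is bounded, and also that $z_n\le(\beta-1)u_n+C$.

Let $n'>n$ be the first index with $\epsilon_{n'}\le\epsilon_n^2$. Then $u_{n'-1}\le z_n$. Since $\beta(\beta-1)/2<3$, for large $n$ we obtain
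$$u_{n'}\le\tfrac\beta2\,z_n+C\le3u_n .$$
On the other hand, \eqref{dens} and \eqref{logs} give
$$v_{n'}-u_{n'}\ge2v_n-z_n-\log2\ge3v_n-\beta u_n-C,$$
and the right-hand side is positive for large $n$. Dividing by $u_{n'}\le 3u_n$, we find
$$a_{n'}\ge a_n+1-\frac\beta3-\frac{C}{u_n}.$$
Since $\beta<3$, this is impossible along a subsequence for which $a_n$ tends to its finite upper limit.
\end{proof}

We now construct the potential. Let $g$, $U$ and $r$ be as in Theorem \ref{main}. Choose $\rho$, $\beta$, $\delta>0$ and an integer $k$, in this order, so that
\begin{equation}\label{param}
r<\rho<\tfrac52,\qquad \rho+\tfrac12<\beta<3,\qquad
\gamma:=\beta(1-\delta)-\rho-\tfrac12-4\delta>0,\qquad \gamma k\ge27 .
\end{equation}
From now on, distances in $\T$, $\R^2$ and $\T\times\R^2$ are Euclidean, while $|\dot\sigma|$ still refers to $g$. At level $j$ we always write $s=2^{-j}$.

Fix a smooth function $\chi\ge0$ on $\R^2$, supported in the disc of radius $3$, with $\chi\ge1$ on the closed unit disc. For $j\ge3$ and $z$ in the grid $G_j=s\Z^2/\Z^2$, let $\chi_{j,z}(x)=\chi((x-z)/s)$, regarded as a function on $\T$. Let $\omega_{j,z}$ be independent standard Gaussian variables. For a fixed $j_0\ge3$, put
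\begin{equation}\label{series}
V_j=s^\rho\sum_{z\in G_j}\omega_{j,z}\,\chi_{j,z},\qquad V=\sum_{j\ge j_0}V_j,\qquad W=U+V .
\end{equation}
We write $V_{<j}$ for the sum of the levels below $j$. By the Borel--Cantelli lemma, almost surely $\max_z|\omega_{j,z}|\le j$ for all large $j$. The supports at one level have bounded overlap, so in that case $\|V_j\|_{C^l}\le Cj\,s^{\rho-l}$ for $0\le l\le3$. Thus, almost surely,
\begin{equation}\label{tail}
\text{the series \eqref{series} converges in $C^r$,}\qquad \|V-V_{<j}\|_{C^1}=o(s).
\end{equation}

Let $N_j$ be the set of points $(x,v)\in G_j\times s\Z^2$ with $v$ in the disc of radius $j$. For $w\in N_j$, solve \eqref{newton} with the potential $U+V_{<j}$ and the initial condition $w$. Let $a(w)\subset\T$ be the arc traced during the time interval $[0,1/j]$. Define
$$Z(w)=\{z\in G_j:\operatorname{dist}(z,a(w))\le2s\},\qquad \Phi_w=\sum_{z\in Z(w)}\chi_{j,z}.$$
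Then $\Phi_w\ge1$ at every point within distance $s$ of $a(w)$, and $\supp\Phi_w$ lies within distance $5s$ of $a(w)$. These objects depend only on the levels below $j$.

\begin{Def}\label{datum}
A {\em datum of level $j$} consists of the following.
\begin{itemize}
\item[(D1)] Points $w_1,\dots,w_k\in N_j$, all within distance $js^{1-\delta}$ of $w_1$, such that $\#Z(w_i)\le1/s$ and the functions $\Phi_i=\Phi_{w_i}$ have pairwise disjoint supports.
\item[(D2)] An energy $E\in s^6\Z\cap[-j,j]$.
\item[(D3)] A boundary condition of one of two types. The first type is a vector $v\in\Z^2$ of norm at most $s^{-2}$; a curve satisfies it if it is closed with homology class $v$. The second type is a pair of closed squares $A\subset[0,1]^2$ and $A'\subset[-2s^{-2},2s^{-2}]^2$ of the grid $s^3\Z^2$; a curve satisfies it if it has a lift which starts in $A$ and ends in $A'$.
\end{itemize}
\end{Def}

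Given a datum, let $\mathcal C_0$ be the class of Lipschitz curves which satisfy the boundary condition and avoid all the sets $\supp\Phi_l$. For $1\le i\le k$, let $\mathcal C_i$ be the class of Lipschitz curves which satisfy the boundary condition, avoid $\supp\Phi_l$ for every $l\ne i$, and have
$$\int\Phi_i(\sigma)\,|\dot\sigma|\,dt\ge j^{-2}.$$
For $0\le i\le k$ put $F_i=\inf_{\sigma\in\mathcal C_i}\ell(\sigma)$. Here $\ell$ is the action \eqref{action} at the energy $E$ of the datum, with $E-W$ replaced by its positive part. For fixed classes, $F_i$ is an upper semicontinuous function of $W$, so it is measurable. We say that the datum is {\em tied} if all the $F_i$ are finite and
\begin{equation}\label{tied}
0<E-W\le j\ \text{ on }\T,\qquad |F_i-F_0|\le2s^{\beta(1-\delta)}\quad(1\le i\le k).
\end{equation}

\begin{Lem}\label{isolation}
Almost surely, only finitely many levels have a tied datum.
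\end{Lem}

\begin{proof}
Condition on the levels below $j$. This determines the list of data of level $j$. Fix one datum, and write $Z_i=Z(w_i)$. These sets are disjoint, so
$$Y_i=(\#Z_i)^{-1/2}\sum_{z\in Z_i}\omega_{j,z},\qquad 1\le i\le k,$$
are independent standard Gaussian variables. The orthogonal decomposition of the Gaussian vector $(\omega_{j,z})_z$ gives
$$W=W'+s^\rho\sum_{i=1}^k(\#Z_i)^{-1/2}\,Y_i\,\Phi_i ,$$
where $W'$ is independent of $(Y_1,\dots,Y_k)$. Condition also on $W'$. By the definition of the classes, $F_0$ is now a constant and $F_i$ is a function of $Y_i$ alone. We may assume that they are finite.

Let $D_i$ be the set of values of $Y_i$ for which $0<E-W\le j$ on $\supp\Phi_i$. Take $y<y'$ in $D_i$. When $Y_i$ changes from $y$ to $y'$, the potential increases by at least $(y'-y)s^{\rho+1/2}\Phi_i$, because $\#Z_i\le1/s$. The derivative of $t\mapsto\sqrt{2t}$ is at least $(2j)^{-1/2}$ on $(0,j]$. Hence the action of every curve of $\mathcal C_i$, and so also $F_i$, decreases by at least
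$$(y'-y)\,s^{\rho+1/2}\,j^{-2}\,(2j)^{-1/2}.$$
It follows that the values $Y_i\in D_i$ with $|F_i-F_0|\le2s^{\beta(1-\delta)}$ form a set of diameter at most $6j^3s^{\beta(1-\delta)-\rho-1/2}$. By independence, the datum is tied with probability at most
$$\big(6j^3\,s^{\beta(1-\delta)-\rho-1/2}\big)^k .$$

It remains to count the data. There are at most $Cj^2s^{-4}$ choices of $w_1$, and then at most $Cj^4s^{-4\delta}$ choices of each other $w_i$. There are at most $Cjs^{-6}$ energies and at most $Cs^{-16}$ boundary conditions. By \eqref{param}, the probability that some datum of level $j$ is tied is therefore at most
$$Cj^{7k+3}s^{\gamma k-26}\le Cj^{7k+3}2^{-j}.$$
The Borel--Cantelli lemma finishes the proof.
\end{proof}

The second proposition says that the random potential leaves no room for the fans of Proposition \ref{exist}.

\begin{Prop}\label{nofan}
Almost surely, the following holds for every $E>\max W$, every invariant graph $\xi$ of $(g,W,E)$ and every curve $\Sigma$ as in Lemma \ref{lip}. Each $k$-fan over a sufficiently short arc $J\subset\Sigma$ has excess larger than $|J|^\beta$.
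\end{Prop}

\begin{proof}
Fix a realization which satisfies \eqref{tail} and the conclusion of Lemma \ref{isolation}. Fix also $E$, $\xi$ and $\Sigma$; the constants below may depend on all of these. Let $\sigma_0,\dots,\sigma_k$ be a fan over $J$ with excess at most $|J|^\beta$. Choose $j$ so that
$$(s/2)^{1-\delta}<|J|\le s^{1-\delta}.$$
If $J$ is short, then $j$ is large and $s/|J|$ is small. We show that level $j$ then has a tied datum, which proves the proposition.

For $1\le i\le k$, put $p_i=\phi_{t_1/2}(x_i)$ and let $w_i\in N_j$ be a point nearest to $(p_i,\xi(p_i))$. Since $\xi$ and its flow are Lipschitz,
$$\operatorname{dist}(w_i,w_1)\le C|J|\le js^{1-\delta}.$$
Compare the trajectory $\phi_t(p_i)$ with the trajectory that defines $a(w_i)$. Their initial positions differ by at most $s/\sqrt2$, and so do their initial velocities. By \eqref{tail}, the two forces differ by $o(s)$ and have bounded Lipschitz constants. Gronwall's inequality shows that the velocities differ by at most $Cs$ on $[0,1/j]$. Hence the positions differ by at most $s/\sqrt2+Cs/j\le s$.

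This has three consequences. First, $\Phi_i\ge1$ along the orbit segment $\{\phi_t(p_i):0\le t\le1/j\}$, whose length is at least $c/j\ge j^{-2}$. Second, $\#Z(w_i)\le C(1+1/(js))\le1/s$. Third, $\supp\Phi_i$ lies within distance $6s$ of that orbit segment. As the flow box is bi-Lipschitz and $s/|J|$ is small, we get
$$\supp\Phi_i\subset B(\operatorname{int}J_i).$$
So the supports are pairwise disjoint, and (D1) holds. Moreover, by (F1), each $\sigma_i$ avoids $\supp\Phi_l$ for all $l\ne i$.

By (F3), the curves $\sigma_i$ have Euclidean length at most $C|J|^{-2}\le s^{-2}$. By (F2), they all satisfy one boundary condition as in (D3). Therefore $\sigma_i\in\mathcal C_i$ for $0\le i\le k$.

Since $\theta$ is closed, the number $S=\int_{\sigma_i}\theta$ does not depend on $i$, and $|S|\le Cs^{-2}$. For the same reason, every curve $\sigma$ which satisfies the boundary condition has
$$\ell(\sigma)\ge\int_\sigma\theta\ge S-Cs^3 .$$
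On the other hand, $\ell(\sigma_i)=S+e(\sigma_i)\le S+s^{\beta(1-\delta)}$. So the infima $F_i$, computed at the energy $E$, all lie in the interval
$$\big[\,S-Cs^3,\ S+s^{\beta(1-\delta)}\,\big].$$

Finally, replace $E$ by the point $E'\in s^6\Z$ with $E\le E'<E+s^6$. For large $j$ we have $|E'|\le j$ and $0<E'-W\le j$. The replacement multiplies each action by $1+O(s^6)$, so it changes each $F_i$ by $O(s^4)$. Since $\beta(1-\delta)<3$, condition \eqref{tied} holds at the energy $E'$ when $j$ is large. Thus level $j$ has a tied datum.
\end{proof}

{\bf Proof of Theorem \ref{main}.}
The tails of the series \eqref{series} tend to zero almost surely in the $C^r$ norm. So we can choose $j_0$ such that $\|V\|_{C^r}<\varepsilon$ with positive probability. Take a realization with this property which also satisfies \eqref{tail} and Proposition \ref{nofan}. Then $V\in c^r(\T)$.

Suppose that $(g,U+V,E)$ has an invariant graph for some $E>\max(U+V)$. By Proposition \ref{exist}, there are $k$-fans of excess at most $|J|^\beta$ over arbitrarily short arcs $J$. This contradicts Proposition \ref{nofan}. \qed

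\bigskip
{\bf Remark.} The proof shows that almost every potential \eqref{series} destroys all invariant graphs. The exponent $5/2$ is the exponent $3$ of Proposition \ref{exist}, less the loss $1/2$ that comes from averaging $1/s$ independent bumps along an arc. We do not claim that it is optimal. The KAM theorem shows that some upper bound on $r$ is necessary.

\section{Proofs of Theorems \ref{metrics} and \ref{generic}}

Both proofs combine Theorem \ref{main} with the fact that invariant graphs survive in $C^2$ limits.

\begin{Lem}\label{closed}
Suppose that $g_n\to g$ and $W_n\to W$ in the $C^2$ topology, and that $E_n\to E>\max W$. If each $(g_n,W_n,E_n)$ has an invariant graph, then so does $(g,W,E)$.
\end{Lem}

\begin{proof}
By Lemma \ref{lip}(a), the graphs $\xi_n$ are uniformly bounded and uniformly Lipschitz for large $n$. A subsequence converges uniformly to a continuous field $\xi$ with $\frac12|\xi|^2+W\equiv E$. The corresponding flows converge uniformly on compact sets and bounded time intervals. Hence the graph of $\xi$ is invariant.
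\end{proof}

\subsection{The proof of Theorem \ref{metrics}}

Openness is Lemma \ref{closed} with $W_n=W=0$ and $E_n=E=\frac12$.

For density we may assume that $r\ge2$. Let $g$ be a smooth metric and let $0<\varepsilon<1$. Theorem \ref{main}, applied with $U=0$, gives $V\in c^r(\T)$ with $\|V\|_{C^r}<\varepsilon$ such that $(g,V,1)$ has no invariant graph. By Lemma \ref{closed}, the same holds for $(g,\tilde V,1)$ whenever $\tilde V$ is sufficiently $C^2$-close to $V$. Choose such a $\tilde V\in C^\infty(\T)$ with $\|\tilde V\|_{C^r}<\varepsilon$.

The metric $(1-\tilde V)g$ is smooth and conformal to $g$, and it tends to $g$ in the $C^r$ topology as $\varepsilon\to0$. By the Maupertuis principle its geodesic flow has no invariant graph. \qed

\bigskip
{\bf Proof of Corollary \ref{gaps}.}
We use the following part of Aubry--Mather theory \cite[Section 6]{Ba}. For an irrational oriented direction, the unit velocities of the minimal geodesics with that asymptotic direction form a compact invariant set $K$, and the projection $K\to\T$ is injective. If this projection were onto, $K$ would be the graph of a continuous vector field. So, for a metric without invariant graphs, its image is a proper closed subset of $\T$. Now apply Theorem \ref{metrics}. \qed

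\subsection{The proof of Theorem \ref{generic}}

For $l\ge1$, let $\mathcal O_l$ be the set of $W\in c^r(\T)$ such that $(g,W,E)$ has no invariant graph when
$$1/l\le E-\max W\le l .$$
This set is open by Lemma \ref{closed} and the compactness of the range of energies. It is dense by Theorem \ref{main}, since smooth functions are dense in $c^r(\T)$. The residual set $\mathcal R=\bigcap_l\mathcal O_l$ has the required property. \qed

\bigskip
{\bf Remark.} Each $\mathcal O_l$ contains a $C^r$-dense set of smooth potentials, but $\mathcal R$ need not contain any. Indeed, if $g$ is flat and $W$ is smooth, then $(1-W/E)g$ tends to $g$ in the $C^\infty$ topology as $E\to\infty$. The KAM theorem then provides invariant graphs at all large energies.

\end{document}
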